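\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\wh}{\widehat}

\title[Fourier decay of GMC with arbitrary covariance]
{Fourier decay of Gaussian multiplicative chaos\\ with arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

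\begin{abstract}
We prove that the multiplicative chaos of every Gaussian field is almost
surely a Rajchman measure below its critical parameter. Nothing is assumed
about the covariance. The reference measure may be any measure with an
absolutely continuous convolution power, and the chaos inherits this
property. The proof rests on a convexity principle for random shifts of
Gaussian measure. Under a moment condition, which is automatic for
stationary fields, we show that polynomial Fourier decay in mean at one
parameter implies almost sure polynomial decay throughout the subcritical
phase. Finally, we compute the Fourier dimension for every stationary
log-correlated field on the torus, with a covariance remainder that is
merely bounded. This identifies exactly when the Garban--Vargas formula
holds in that class and gives its replacement when it fails.
\end{abstract}

\maketitle

\section{Introduction}

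\subsection{Background}
Let $G$ be $\R^d$ or $\T^d=(\R/2\pi\Z)^d$, and let $\mu$ be a probability
measure on $G$. By a \emph{Gaussian field} we mean a formal series
$$
 X(x)=\sum_{j\geq1}W_jf_j(x),
$$
where the $W_j$ are independent standard Gaussians and the $f_j:G\to\R$
are arbitrary Borel functions. Put $K_N(x,y)=\sum_{j\leq N}f_j(x)f_j(y)$ and
$$
 M_{\gamma,N}(dx)
 =\exp\Big(\gamma\sum_{j\leq N}W_jf_j(x)-\frac{\gamma^2}2K_N(x,x)\Big)\mu(dx).
$$
We call $\gamma\geq0$ \emph{regular} if the martingale $M_{\gamma,N}(G)$ is
uniformly integrable. The almost sure weak limit $M_\gamma$ is then the
Gaussian multiplicative chaos (GMC) of $X$. The regular parameters form an
interval with supremum $\gamma_c\in[0,\infty]$, and we refer to
$0<\gamma<\gamma_c$ as the \emph{subcritical phase}. This framework contains
the theory of Kahane \cite{Kahane} and its extension by Shamov
\cite{Shamov}. Its best known instance is a log-correlated field, with
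covariance $\log(1/|x-y|)+O(1)$, over Lebesgue measure. There
$\gamma_c=\sqrt{2d}$.

A finite measure $\nu$ is \emph{Rajchman} if
$\wh\nu(\xi)=\int e^{-i\xi\cdot x}\nu(dx)$ tends to zero at infinity. Its
Fourier dimension $\dim_F(\nu)$ is the supremum of the $s\geq0$ for which
$|\wh\nu(\xi)|^2=O(|\xi|^{-s})$. Garban and Vargas \cite{GV} showed that the
chaos of the free field on the circle is Rajchman. They also predicted the
case $d=1$ of the formula $\dim_F(M_\gamma)=D_{\gamma,d}$, where
$$
 D_{\gamma,d}=
 \begin{cases}
 d-\gamma^2,&0<\gamma^2\leq d/2,\\
 (\sqrt{2d}-\gamma)^2,&d/2<\gamma^2<2d
 \end{cases}
$$
is the correlation dimension \cite{Bertacco}. The prediction was confirmed by
Lin, Qiu and Tan \cite{LQT1,LQT2}. Chen, Lin and Qiu \cite{CLQ} obtained the
formula for a particular field on each torus, and Orsoni and Verreault
\cite{OV} for every log-correlated field on $\T^d$ with a smooth covariance
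remainder.

These proofs use the fact that the fine scales of the field are independent,
or nearly so, at distant points. Such structure is absent in general. It
cannot be recovered by comparison either. Kahane's inequality transfers
moments of masses between covariances that differ by a bounded function, but
it says nothing about oscillatory integrals. Two basic questions thus remain.
Is Fourier decay a property of GMC as such, or only of special fields? And what
is the Fourier dimension when the covariance is $\log(1/|x-y|)+O(1)$ and
nothing more is known? We answer the first question throughout the
subcritical phase, and the second for all stationary fields on the torus.

\subsection{Main results}
Absolute continuity refers to Haar measure unless stated otherwise. We write
$m$ for the Haar probability measure on $\T^d$.

\begin{thm}[Rajchman property]\label{thm:rajchman}
Let $X$ be any Gaussian field and let $0<\gamma<\gamma_c$. Suppose that
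$\mu^{*\ell}$ is absolutely continuous for some $\ell\geq1$. Then, for every
integer
$$
 k>\frac1{1-\gamma/\gamma_c},
$$
the measure $M_\gamma^{*k\ell}$ is almost surely absolutely continuous. In
particular, $M_\gamma$ is almost surely Rajchman.

Conversely, for any $\mu$ and $r\geq1$, if $M_\gamma^{*r}$ is almost surely
absolutely continuous, then so is $\mu^{*r}$.
\end{thm}

The hypothesis on $\mu$ holds with $\ell=1$ for Lebesgue measure on any set of
finite positive volume. It also holds for every measure of positive Fourier
dimension, such as surface measure on a sphere.

The number of convolutions is optimal within a factor of two. Indeed,
log-correlated chaos has exact dimension $d(1-\gamma^2/\gamma_c^2)$
\cite{Bertacco,RV}, so $M_\gamma^{*k}$ is singular for
$k<(1-\gamma^2/\gamma_c^2)^{-1}$. The theorem is also a specifically Gaussian
statement. The Riesz product $\prod_j(1+\cos(3^jx+\theta_j))$, with
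independent uniform phases, is a stationary multiplicative chaos of constant
total mass, and it is never Rajchman.

No rate of decay is implied by Theorem \ref{thm:rajchman}, and we shall see
examples of Fourier dimension zero. The next result shows that polynomial
decay can be read from a second moment at an arbitrarily small parameter.

\begin{thm}[Polynomial decay]\label{thm:poly}
Let $\mu$ be any probability measure on $\T^d$ and let $X$ be any Gaussian
field. Let $\gamma_0>0$ be regular, with
$\E[M_{\gamma_0}(\T^d)^p]<\infty$ for some $p>1$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $\sigma,\beta,C>0$ such that, for all $N$ and all $n\in\Z^d$,
$$
 \iint e^{-in\cdot(x-y)}e^{\sigma^2K_N(x,y)}\,\mu(dx)\mu(dy)\leq C(1+|n|)^{-\beta}.
$$
\item For some $\gamma\in(0,\gamma_0)$ and $c>0$, we have
$\E|\wh M_\gamma(n)|=O(|n|^{-c})$.
\item For every $\gamma\in(0,\gamma_0)$ there is $c>0$ such that
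$\E\big[\sup_n|n|^c|\wh M_\gamma(n)|\big]<\infty$.
\end{enumerate}
When they hold, $\dim_F(M_\gamma)>0$ almost surely for each $\gamma\in(0,\gamma_0)$.
\end{thm}

A \emph{stationary} field on $\T^d$ is specified by an even function
$a:\Z^d\to[0,\infty)$, its spectral measure. Its covariance is
$K(x-y)=\sum_na(n)e^{in\cdot(x-y)}$. The $f_j$ are the constant $\sqrt{a(0)}$
and the functions $\sqrt{2a(n)}\cos(n\cdot x)$, $\sqrt{2a(n)}\sin(n\cdot x)$,
listed in consecutive pairs, with one $n$ taken from each pair $\pm n\neq0$.
For stationary fields we always take $\mu=m$.

\begin{cor}[Stationary fields]\label{cor:stationary}
For a stationary field, the moment hypothesis of Theorem \ref{thm:poly} holds
for every $0<\gamma_0<\gamma_c$. If moreover $K$ belongs to a Sobolev space
$H^\varepsilon(\T^d)$ with $\varepsilon>0$, then $\dim_F(M_\gamma)>0$ almost
surely for each $0<\gamma<\gamma_c$.
\end{cor}

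For log-correlated fields we determine the exponent.

\begin{thm}[Exact Fourier dimension]\label{thm:exact}
Let $X$ be a stationary field on $\T^d$ with covariance
$K(x)=\log(1/|x|)+g(x)$, where $g$ is bounded and measurable. Let $a=\wh K$,
let $0<\gamma<\sqrt{2d}$, and put $D=D_{\gamma,d}$. Then, almost surely,
\begin{equation}\label{eq:formula}
 \dim_F(M_\gamma)
 =\liminf_{|n|\to\infty}\ \frac{-1}{\log|n|}\,
 \log\sum_{\xi\in\Z^d}\frac{a(\xi)}{(1+|n-\xi|)^{D}}.
\end{equation}
Equivalently, $\dim_F(M_\gamma)$ is the supremum of the $s\in[0,D]$ for which
\begin{equation}\label{eq:balls}
 \sum_{|\xi-n|\leq R}a(\xi)\leq C_sR^D|n|^{-s}
 \qquad\text{for all $n\in\Z^d$ and all integers $1\leq R\leq|n|/4$.}
\end{equation}
\end{thm}

The Garban--Vargas formula therefore holds precisely when the spectral measure
obeys a Frostman condition of exponent $D$ on dyadic annuli, up to
subpolynomial losses. To illustrate this, let $K_*$ be the log-correlated
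kernel with Fourier coefficients $c_d|n|^{-d}$ for $n\neq0$.

\begin{cor}[Rough remainders]\label{cor:rough}
In the setting of Theorem \ref{thm:exact}, the following hold almost surely.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\beta=\liminf_{|n|\to\infty}\log(1/a(n))/\log|n|$, then
$\beta D/d\leq\dim_F(M_\gamma)\leq\min\{\beta,D\}$. In particular, the Fourier
dimension is positive if and only if $\wh K$ decays polynomially.
\item If $K-K_*\in C^\alpha(\T^d)$, then $\dim_F(M_\gamma)\geq\min\{\alpha,D\}$.
For each noninteger $\alpha>0$, equality holds for some such $K$.
\item For all $u\geq0$ and $0\leq v<1$ there is a covariance $K$, with $K-K_*$
continuous, for which $\dim_F(M_\gamma)=\min\{D_{\gamma,d},\,u+vD_{\gamma,d}\}$
at every subcritical $\gamma$.
\end{enumerate}
\end{cor}

Thus $D_{\gamma,d}$ is the exact H\"older threshold for the Garban--Vargas
formula. A continuous remainder can produce any Fourier dimension in
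$[0,D_{\gamma,d}]$, and it can create new phase transitions in $\gamma$.

\subsection{Comparison with previous work and related models}
Deducing the Rajchman property from a convolution power is the strategy of
Garban and Vargas \cite{GV}. For the circle field they prove that
$M_\gamma^{*k}$ has a density when $\gamma^2<(1-1/k)\gamma_c^2$, using
capacity estimates and a second moment restricted to good points. Theorem
\ref{thm:rajchman} reaches the range $\gamma<(1-1/k)\gamma_c$ for every field
by a different argument. Earlier, Falconer and Jin \cite{FJ} had obtained
polynomial decay for planar Liouville measure at small $\gamma$, and Shmerkin
and Suomala \cite{SS} for classes of spatially independent martingales.

Part (i) of Corollary \ref{cor:rough} with $\beta=d$, together with the smooth
transfer principle of \cite{OV}, recovers the torus theorem of that paper. We
do not treat its exact formulas for domains and hypersurfaces. For $d\leq2$,
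Lin, Qiu and Tan \cite{LQT2} note that a H\"older condition of order
$D_{\gamma,d}$ is enough for their argument, provided an additional kernel is
positive definite. They also point out that continuity of the remainder
should not suffice. Theorem \ref{thm:exact} measures its effect exactly.
Recent results on critical chaos \cite{CCFG1,CCFG2,Wong} and complex chaos
\cite{Guo} concern other parameter ranges, for smooth or $\star$-scale
invariant covariances.

The description of GMC by random shifts comes from Sato and Tamashiro
\cite{ST} and Shamov \cite{Shamov}, and Lemma \ref{lem:wick} is close in spirit
to Shamov's work on the covariance kernel. The use of reverse
hypercontractivity in Section \ref{sec:stationary} follows the method of Liu,
van Handel and Verd\'u \cite{LHV} for strong converses in information theory.
In Section \ref{sec:exact}, the zero--one law and the passage from large coarse
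values to large masses are as in \cite{OV}.

\subsection{Proof overview}
Write $W=(W_j)$ and $Y=(f_j)$. A parameter $\gamma$ is regular exactly when the
law of $W+\gamma Y(x)$, with $x\sim\mu$, is absolutely continuous with respect
to that of $W$. Take $\mu=m$, sample $x_1,\dots,x_k$, and put
$S=\sum_aY(x_a)$ and $u=\sum_ax_a$. To show that $M_\gamma^{*k}$ has a density,
we need the same property for $W+\gamma S$ conditionally on $u$.

If one point is omitted from $S$, the remaining sum is independent of $u$ and
the conditioning disappears. The average of these $k$ shortened sums is
$(1-1/k)S$, as in the Loomis--Whitney inequality. Our main observation is that
admissible random shifts form a convex set, however they depend on one another.
This proves Theorem \ref{thm:rajchman}.

A quantitative form of this argument puts the density in some $L^q$ with
$q>1$, where the Ornstein--Uhlenbeck semigroup is analytic. The two-constants
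theorem then carries polynomial decay from very small parameters to $\gamma$.

For Theorem \ref{thm:exact} we cut the spectrum into a bounded number of
blocks. Distant values of a block may have covariance of order one. However,
the terms of degree at least $\eta\log N$ in its Wick exponential decorrelate
faster than every power of $N$, and the remaining terms have variance only a
small power of $N$. This dichotomy replaces spatial independence. The matching
obstruction comes from the first-order response of $\wh M_\gamma(n)$ to a small
independent portion of the field.

\subsection{Further questions}
For general fields $\gamma_c$ may itself be regular, in which case
\cite{Shamov} also calls $M_{\gamma_c}$ subcritical. Our argument does not
reach this endpoint. We do not know whether $1-1/k$ can be replaced by
$\sqrt{1-1/k}$ for every field, nor what replaces \eqref{eq:formula} without
stationarity.

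\subsection{Organization of the paper}
Section \ref{sec:prelim} collects standard tools. Section \ref{sec:convex}
proves the convexity principle and Theorem \ref{thm:rajchman}, and Section
\ref{sec:poly} proves Theorem \ref{thm:poly} and Corollary
\ref{cor:stationary}. Section \ref{sec:exact} treats log-correlated fields and
depends only on Section \ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The relation $A\lesssim B$ means $A\leq CB$. The constant may depend on the
field and on fixed parameters, but not on truncation levels, scales or
frequencies. On $\T^d$, $|x|$ is the distance to the origin, and Fourier
coefficients of functions are taken with respect to $m$.

We denote by $\sP$ the law of $W$ on $\Omega=\R^\N$. Points sampled from $\mu$
are always independent of one another and of $W$. For $w,y\in\Omega$ put
$$
 \cE_N(w,y)=\exp\sum_{j\leq N}\big(w_jy_j-y_j^2/2\big).
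$$
With $Y(x)=(f_j(x))_{j\geq1}$, we have
$M_{\gamma,N}(w,dx)=\cE_N(w,\gamma Y(x))\mu(dx)$. Its total mass is denoted by
$Z_{\gamma,N}(w)$, and $Z_\gamma^*=\sup_NZ_{\gamma,N}$. Doob's inequality gives
$Z_\gamma^*<\infty$ for $\sP$-almost every $w$. For all $w$, $x$ and $b\in\R$,
\begin{equation}\label{eq:insert}
 Z_{\gamma,N}(w+bY(x))=\int e^{\gamma bK_N(x,y)}M_{\gamma,N}(w,dy).
\end{equation}

\subsection{Chaos and random shifts}
If $F(w,x)\geq0$ depends on $w$ only through $w_1,\dots,w_N$, the Cameron--Martin
formula gives
\begin{equation}\label{eq:CM}
 \E\int F(W,x)M_{\gamma,N}(dx)=\E\big[F(W+\gamma Y(x),x)\big],\qquad x\sim\mu.
\end{equation}
Thus $Z_{\gamma,N}$ is the density with respect to $\sP$, on the first $N$
coordinates, of the law of $W+\gamma Y(x)$. It follows that $\gamma$ is regular
if and only if this law is absolutely continuous with respect to $\sP$. Its
density is then $Z_\gamma=M_\gamma(G)$.

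\begin{lem}\label{lem:sums}
Let $\gamma$ be regular and let $\sQ_r$ be the law of
$W+\gamma\sum_{a\leq r}Y(x_a)$. Then $\sQ_r\ll\sP$. If $Z_\gamma\in L^p$ with
$p>1$, then $\sQ_r(E)\lesssim\sP(E)^{\theta^r}$ for all Borel sets $E$, where
$\theta=1-1/p$.
\end{lem}

\begin{proof}
For $r=1$, use the definition and H\"older's inequality. In general,
$\sQ_r(E)=\E[\sQ_{r-1}(E-\gamma Y(x))]$, while
$\E[\sP(E-\gamma Y(x))]=\sQ_1(E)$. Both claims follow by induction, the second
with Jensen's inequality.
\end{proof}

\subsection{Gaussian and analytic tools}
The Ornstein--Uhlenbeck semigroup is
$P_tF(w)=\E[F(e^{-t}w+\sqrt{1-e^{-2t}}\,W)]$. It satisfies
\begin{equation}\label{eq:OU}
 P_t\cE_N(\cdot,y)=\cE_N(\cdot,e^{-t}y).
\end{equation}
In particular, regularity and $L^p$ bounds pass to smaller parameters. We use
five classical results.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item \emph{Hypercontractivity} \cite[Chapter 5]{Janson}. If $1<p\leq q<\infty$
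and $e^{-2t}\leq(p-1)/(q-1)$, then $\|P_tF\|_q\leq\|F\|_p$. Consequently, if
$F=\sum_jF_j$ is a Wiener chaos expansion and $q\geq2$, then
$\|F\|_q^2\leq\sum_j(q-1)^j\|F_j\|_2^2$.

\item \emph{Reverse hypercontractivity} \cite{Borell,MOS}. For Borel sets $A,B$
and $t>0$,
$\int\1_A\,P_t\1_B\,d\sP\geq(\sP(A)\sP(B))^{1/(1-e^{-t})}$.

\item \emph{Analyticity} \cite[Chapter III]{Stein}. For $1<q<\infty$, the
semigroup $P_t$, acting on the first variable in $L^q(\sP\otimes m)$, extends
to a holomorphic family of contractions on an open sector containing
$(0,\infty)$.

\item \emph{Two-constants theorem} \cite[Section 4.3]{Ransford}. Let
$\mathcal D\subset\mathbb C$ be a domain, $I\subset\mathcal D$ a nondegenerate
compact segment and $z_0\in\mathcal D$. There is $\omega>0$ with the following
property. If $F$ is holomorphic with values in a Banach space, $\|F\|\leq A$ on
$\mathcal D$ and $\|F\|\leq A\varepsilon$ on $I$, then
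$\|F(z_0)\|\leq A\varepsilon^\omega$. The vector-valued case follows from the
scalar one by duality.

\item \emph{Kahane's moment bound} \cite{Kahane,RV}. Let $1<q<2d/\gamma^2$. If a
continuous centered Gaussian field $\Xi$ on $[0,1]^d$ has covariance at most
$\log_+(1/|x-y|)+C$, then the $q$-th moment of
$\int e^{\gamma\Xi-\gamma^2\E[\Xi^2]/2}\,dx$ is bounded in terms of
$C,\gamma,q,d$ alone.
\end{enumerate}

\section{Convexity and the Rajchman property}\label{sec:convex}

\subsection{A convexity principle}

\begin{prop}\label{prop:convex}
Let $(S_1,\dots,S_k,u)$ be a random element of $\Omega^k\times\T^d$,
independent of $W$, and let $S$ be a fixed convex combination of
$S_1,\dots,S_k$. Denote by $\sQ^{(j)}$ the law of $(W+S_j,u)$ and by $\sQ$ the
law of $(W+S,u)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\sQ^{(j)}\ll\sP\otimes m$ for every $j$, then $\sQ\ll\sP\otimes m$.
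\item If $\sQ^{(j)}(E)\lesssim(\sP\otimes m)(E)^\theta$ for some $\theta>0$, all
$j$ and all Borel sets $E$, then the density of $\sQ$ lies in
$L^q(\sP\otimes m)$ for $1\leq q<1+\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
The variable $u$ has a density $\phi$. Let $\kappa_v$ be the conditional law of
$S$ given $u=v$, and define
$$
 U_N(w,v)=\phi(v)\int\cE_N(w,y)\,\kappa_v(dy),\qquad U^*=\sup_NU_N.
$$
By the Cameron--Martin formula, $U_N$ is the density of $\sQ$ on the
$\sigma$-field generated by $w_1,\dots,w_N$ and $v$. It is therefore a
nonnegative martingale of mean one under $\sP\otimes m$, and
$(\sP\otimes m)(U^*>t)\leq1/t$.

As an average of exponentials of affine functions, $U_N(\cdot,v)$ is convex.
Hence
$$
 U_N(W+S,u)\leq\max_jU^*(W+S_j,u),
$$
and so, uniformly in $N$,
\begin{equation}\label{eq:UI}
 \int_{\{U_N>t\}}U_N\,d(\sP\otimes m)=\sQ(U_N>t)\leq\sum_{j\leq k}\sQ^{(j)}(U^*>t).
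\end{equation}
In case (i) the right side tends to zero as $t\to\infty$. The martingale is
then uniformly integrable, and its limit is a density for $\sQ$. In case (ii)
the right side is $O(t^{-\theta})$, so that
$\int U_N^q\,d(\sP\otimes m)=\int U_N^{q-1}d\sQ$ is bounded for $q-1<\theta$.
\end{proof}

\begin{rmk}
With $u$ uniform and independent of everything else, the proposition shows that
$Y\mapsto1/\gamma_c$ is a seminorm on the fields with $\gamma_c>0$. No
independence between the summands is needed.
\end{rmk}

\subsection{Products of the chaos}
Let $\pi:G\to\T^d$ be the quotient map or the identity. Fix $r\geq2$. For
$\mathbf x=(x_1,\dots,x_r)\in G^r$ put
\begin{equation}\label{eq:replicas}
 S=\sum_aY(x_a),\qquad u=\sum_a\pi(x_a),\qquad V_N=\sum_{a<b}K_N(x_a,x_b).
\end{equation}
The chaos of the field $\sum_aX(x_a)$ is approximated by
$\widetilde M_{\gamma,N}=\cE_N(W,\gamma S)\mu^{\otimes r}$, and
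\begin{equation}\label{eq:wick}
 M_{\gamma,N}^{\otimes r}=e^{\gamma^2V_N}\widetilde M_{\gamma,N}.
\end{equation}
Let $\gamma$ be regular. The measures $\nu_N=u_*M_{\gamma,N}^{\otimes r}$
converge weakly to $\nu=\pi_*(M_\gamma^{*r})$, almost surely. By Lemma
\ref{lem:sums}, the martingale $\widetilde\nu_N=u_*\widetilde M_{\gamma,N}$ is
uniformly integrable. It has an almost sure weak limit $\widetilde\nu$, whose
mean is $\pi_*(\mu^{*r})$.

\begin{lem}\label{lem:wick}
If $0<\gamma<\gamma_c$, then $\nu$ and $\widetilde\nu$ are almost surely mutually
absolutely continuous.
\end{lem}

\begin{proof}
We first show that the random variables
$$
 \varepsilon_{N,t}=M_{\gamma,N}^{\otimes r}(V_N>t),\qquad
 \widetilde\varepsilon_{N,t}=\widetilde M_{\gamma,N}(V_N<-t)
$$
tend to zero in probability as $t\to\infty$, uniformly in $N$.

Choose a regular $\gamma_0>\gamma$. Put $b=\gamma_0-\gamma$ and
$I_N(x)=Z_{\gamma,N}(W+bY(x))$. By \eqref{eq:insert} and Markov's inequality,
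$$
 M_{\gamma,N}^{\otimes2}(K_N>t)
 \leq Z_{\gamma,N}\big(M_{\gamma,N}(I_N>t)+te^{-\gamma bt}\big).
$$
By \eqref{eq:CM},
$\E[M_{\gamma,N}(I_N>t)]\leq\PP(Z_\gamma^*(W+\gamma_0Y(x))>t)$. This tends to
zero because $\gamma_0$ is regular and $Z_\gamma^*$ is $\sP$-almost surely
finite. Since
$\varepsilon_{N,t}\leq r^2Z_{\gamma,N}^{r-2}M_{\gamma,N}^{\otimes2}(K_N>t/r^2)$,
the claim for $\varepsilon_{N,t}$ follows.

Next, the identity $\E[M_{\gamma,N}]=\mu$ and \eqref{eq:insert} give
$$
 \mu^{\otimes2}(K_N<-t)
 \leq\E\Big[\min\big\{Z_{\gamma,N},\,e^{-\gamma^2t}Z_\gamma^*(W-\gamma Y(x))\big\}\Big].
$$
By symmetry of $\sP$, the law of $W-\gamma Y(x)$ is absolutely continuous with
respect to $\sP$. The second entry of the minimum therefore tends to zero almost
surely, while the first is uniformly integrable. So the right side tends to zero
uniformly in $N$. The same is then true of
$\E[\widetilde\varepsilon_{N,t}]=\mu^{\otimes r}(V_N<-t)$.

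For continuous $0\leq\varphi\leq1$, \eqref{eq:wick} gives
$\nu_N(\varphi)\leq e^{\gamma^2t}\widetilde\nu_N(\varphi)+\varepsilon_{N,t}$.
Letting $N\to\infty$, we see that the part of $\nu$ singular with respect to
$\widetilde\nu$ has mass at most $\liminf_N\varepsilon_{N,t}$. By Fatou's lemma
this bound tends to zero in probability as $t\to\infty$. Hence
$\nu\ll\widetilde\nu$ almost surely. The reverse relation follows in the same
way from $\widetilde\varepsilon_{N,t}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rajchman}}
A finite positive measure on $G$ is absolutely continuous if and only if its
image under $\pi$ is. Take $r=k\ell$ and $\gamma_0=\gamma k/(k-1)$. The
condition on $k$ says that $\gamma_0<\gamma_c$.

Split $x_1,\dots,x_r$ into $k$ groups of size $\ell$, and let $S^{(j)}$ be the
sum of the $Y(x_a)$ outside the $j$-th group. Then
\begin{equation}\label{eq:average}
 \gamma S=\frac1k\sum_{j\leq k}\gamma_0S^{(j)}.
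\end{equation}
Conditionally on $W$ and on the points outside the $j$-th group, the law of $u$
is a translate of $\pi_*(\mu^{*\ell})$, which is absolutely continuous. By Lemma
\ref{lem:sums}, the law of $(W+\gamma_0S^{(j)},u)$ is thus absolutely continuous
with respect to $\sP\otimes m$.

Proposition \ref{prop:convex} now provides a density $U$ for $(W+\gamma S,u)$.
In the notation of its proof, $\widetilde\nu_N=U_N(W,\cdot)m$ and $U_N\to U$ in
$L^1(\sP\otimes m)$. Hence $\widetilde\nu=U(W,\cdot)m$ almost surely, and Lemma
\ref{lem:wick} shows that $M_\gamma^{*r}$ is absolutely continuous. By the
Riemann--Lebesgue lemma, $\wh M_\gamma(\xi)^r\to0$.

Conversely, if $\nu$ is almost surely absolutely continuous, then so is
$\widetilde\nu$, and so is its mean $\pi_*(\mu^{*r})$. For $r=1$ simply use
$\E[M_\gamma]=\mu$.\qed

\section{Polynomial decay}\label{sec:poly}

\subsection{Proof of Theorem \ref{thm:poly}}
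We may assume $p\leq2$. The double integral in (i) equals
$\E|\wh M_{\sigma,N}(n)|^2$. Clearly (iii) implies (ii). If (ii) holds, we
interpolate with $\|\wh M_\gamma(n)\|_p\leq\|Z_{\gamma_0}\|_p$ to obtain
polynomial decay in $L^q$ for $1<q<p$. Then (T1) and \eqref{eq:OU} give (i)
with $\sigma=\gamma\sqrt{q-1}$.

Assume now (i), and fix $0<\gamma<\gamma_0$. Choose integers $k,\ell$ such that
$$
 \gamma<\gamma_1:=(1-1/k)\gamma_0,\qquad \ell\beta>2d,
$$
and put $r=k\ell$. Since $|\wh\mu(n)|^2\leq\E|\wh M_{\sigma,N}(n)|^2$, the
measure $\mu^{*\ell}$ has summable Fourier coefficients, hence a bounded
density. In the notation \eqref{eq:replicas}, define
$$
 \Psi_N^{\alpha,\lambda}(n)
 =\int e^{-in\cdot u}e^{\lambda V_N}\cE_N(W,\alpha S)\,d\mu^{\otimes r}.
$$
By \eqref{eq:wick}, $\Psi_N^{\gamma,\gamma^2}(n)=\wh M_{\gamma,N}(n)^r$. We write
$\|\Psi\|_{(j)}=\max\{|\Psi(n)|:2^j\leq|n|<2^{j+1}\}$. We shall estimate this
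quantity for small $\alpha$ and $\lambda$, and then increase the two parameters
in turn. All bounds are uniform in $N$.

\smallskip
\noindent\emph{Small parameters.}
Put $\sigma_1^2=\sigma^2/(2r-1)$ and $\lambda_0=\sigma_1^2/(2r)$. Let
$\alpha^2,\lambda\in[0,2\lambda_0]$. The $r\times r$ matrix with diagonal entries
$\sigma_1^2-\alpha^2$ and other entries $\lambda-\alpha^2$ is diagonally
dominant, hence positive semidefinite. Let $(W_i^1,\dots,W_i^r)$, $i\geq1$, be
independent centered Gaussian vectors with this covariance, independent of $W$.
Each sequence $\overline W^a=(\alpha W+W^a)/\sigma_1$ has law $\sP$, and
$$
 \E\Big[\prod_{a\leq r}\cE_N\big(\overline W^a,\sigma_1Y(x_a)\big)\,\Big|\,W\Big]
 =e^{\lambda V_N}\cE_N(W,\alpha S).
$$
So $\Psi_N^{\alpha,\lambda}(n)$ is a conditional expectation of a product of $r$
variables, each distributed as $\wh M_{\sigma_1,N}(n)$. By H\"older's inequality
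and (T1),
\begin{equation}\label{eq:small}
 \|\Psi_N^{\alpha,\lambda}(n)\|_2
 \leq\|\wh M_{\sigma_1,N}(n)\|_{2r}^r
 \leq\|\wh M_{\sigma,N}(n)\|_2^r\lesssim(1+|n|)^{-\beta r/2}.
\end{equation}
Summing the squares over an annulus and using $\beta r\geq d+1$, we get
\begin{equation}\label{eq:small2}
 \E\|\Psi_N^{\alpha,\lambda}\|_{(j)}^2\lesssim2^{-j},
 \qquad\alpha^2,\lambda\in[0,2\lambda_0].
\end{equation}
At $n=0$, \eqref{eq:small} also gives $\int e^{\lambda V_N}d\mu^{\otimes r}\lesssim1$
for $0\leq\lambda\leq2\lambda_0$.

\smallskip
\noindent\emph{Increasing $\alpha$.}
Let $\phi$ be the density of $u$, let $\kappa_v$ be the conditional law of
$\mathbf x$ given $u=v$, and set
$$
 U_N^{\alpha,\lambda}(w,v)=\phi(v)\int e^{\lambda V_N}\cE_N(w,\alpha S)\,d\kappa_v.
$$
The Fourier coefficients of $U_N^{\alpha,\lambda}(W,\cdot)$ are the
$\Psi_N^{\alpha,\lambda}(n)$. Since $\mu^{*\ell}$ has a bounded density, Lemma
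\ref{lem:sums} and Jensen's inequality give, for some $\theta'\in(0,1)$,
$$
 \PP\big((W+\gamma_0S^{(i)},u)\in E\big)
 \lesssim\int\sP(E_v)^{\theta'}m(dv)\leq(\sP\otimes m)(E)^{\theta'},
$$
where $E_v$ is the section of $E$ at $v$. As in \eqref{eq:average}, $\gamma_1S$
is the average of the $\gamma_0S^{(i)}$. By Proposition \ref{prop:convex}(ii),
$U_N^{\gamma_1,0}$ is bounded in $L^{q_0}(\sP\otimes m)$ for some $q_0>1$.

For $0\leq\lambda\leq\lambda_0$, Cauchy--Schwarz gives
$U_N^{\gamma_1,\lambda}\leq(U_N^{\gamma_1,0}U_N^{\gamma_1,2\lambda})^{1/2}$.
Moreover
$\|U_N^{\gamma_1,2\lambda}\|_1=\int e^{2\lambda V_N}d\mu^{\otimes r}\lesssim1$.
Thus $U_N^{\gamma_1,\lambda}$ is bounded in $L^q$, where $2/q=1+1/q_0$. Note
that $1<q<2$.

Let $F(z)$ be the vector of Fourier coefficients of $P_zU_N^{\gamma_1,\lambda}$
in the $j$-th annulus, with norm $(\E\|\cdot\|_{(j)}^q)^{1/q}$. By (T3), $F$ is
holomorphic and uniformly bounded on a fixed sector. By \eqref{eq:OU},
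$F(t)=\Psi_N^{\gamma_1e^{-t},\lambda}$ for $t>0$. So \eqref{eq:small2} gives
$\|F(t)\|\lesssim2^{-j/2}$ on a fixed segment of large $t$. Applying (T4) at
$z_0=\log(\gamma_1/\gamma)$, we find $c_1>0$ such that
\begin{equation}\label{eq:alpha}
 \E\|\Psi_N^{\gamma,\lambda}\|_{(j)}\lesssim2^{-c_1j},\qquad0\leq\lambda\leq\lambda_0.
\end{equation}

\smallskip
\noindent\emph{Increasing $\lambda$.}
Put $\theta=1-1/p$ and $b=\gamma_0-\gamma$, and let $I_N$ be as in Lemma
\ref{lem:wick}. Define $\lambda_1>\gamma^2$ by
$\binom r2(\lambda_1-\gamma^2)=\theta\gamma b$. Using \eqref{eq:wick},
convexity of the exponential, Jensen's inequality and \eqref{eq:insert}, we obtain
$$
 \Psi_N^{\gamma,\lambda_1}(0)
 \leq Z_{\gamma,N}^{r-2}\int e^{\theta\gamma bK_N}dM_{\gamma,N}^{\otimes2}
 \leq Z_{\gamma,N}^{r-1-\theta}\int I_N^\theta\,dM_{\gamma,N}.
$$
By \eqref{eq:CM} and H\"older's inequality, the last integral has mean
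$$
 \E\big[Z_{\gamma,N}(W+\gamma_0Y(x))^\theta\big]
 =\E\big[Z_{\gamma,N}^\theta Z_{\gamma_0,N}\big]\leq\|Z_{\gamma_0}\|_p.
$$
Both $Z_{\gamma,N}$ and $\Psi_N^{\gamma,0}(0)$ have mean one. For $A\geq1$, the event
$$
 \mathcal G=\big\{\Psi_N^{\gamma,0}(0)+\Psi_N^{\gamma,\lambda_1}(0)\leq A\big\}
$$
therefore satisfies $\PP(\mathcal G^c)\lesssim A^{-1/r}$.

On the strip $0<\operatorname{Re}\lambda<\lambda_1$ we have
$|e^{\lambda V_N}|\leq1+e^{\lambda_1V_N}$. Hence
$\lambda\mapsto\1_{\mathcal G}\Psi_N^{\gamma,\lambda}$ is holomorphic there for
the norm $\E\|\cdot\|_{(j)}$, and bounded by $A$. By \eqref{eq:alpha} and (T4)
at $\lambda=\gamma^2$, there is $c_2>0$ such that, uniformly in $A$,
$$
 \E\big[\1_{\mathcal G}\|\wh M_{\gamma,N}\|_{(j)}^r\big]\lesssim A2^{-c_2j}.
$$
On $\mathcal G^c$ we bound the coefficients by $Z_{\gamma,N}$, which is bounded
in $L^p$. This gives
$$
 \E\|\wh M_{\gamma,N}\|_{(j)}\lesssim(A2^{-c_2j})^{1/r}+A^{-\theta/r}.
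$$
With $A=2^{c_2j/2}$ the right side is $O(2^{-c_3j})$ for some $c_3>0$. By
Fatou's lemma the same bound holds for $M_\gamma$. Summing over $j$ proves (iii)
with $c=c_3/2$.\qed

\subsection{Proof of Corollary \ref{cor:stationary}}\label{sec:stationary}
Here we only use truncations $N$ that contain whole cosine--sine pairs, also in
the definition of $Z^*$. Choose $\gamma_0<\gamma'<\gamma_c$ and write
$\gamma_0/\gamma'=e^{-t}$ and $\theta=1-e^{-t}$.

A translation of the torus acts on $\Omega$ by rotating each pair of
coordinates. This action preserves $\sP$ and $Z^*_{\gamma'}$, and it is
transitive on the vectors $Y(x)$. The law of $Z^*_{\gamma'}(W+\gamma'Y(x))$ is
therefore the same for every $x$. This variable is almost surely finite because
$\gamma'$ is regular. So, for some $A$, all the sets
$$
 B_x=\{w:Z^*_{\gamma'}(w+\gamma'Y(x))\leq A\}
$$
have measure at least $1/2$. For a Borel set $E\subset\Omega$, (T2) and Jensen's
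inequality give
\begin{align*}
 A\,\sP(E)
 &\geq\int_{\{Z^*_{\gamma'}\leq A\}}(P_t\1_E)\,Z_{\gamma'}\,d\sP
 =\iint\1_{B_x}\,P_t\1_{E-\gamma_0Y(x)}\,d\sP\,m(dx)\\
 &\geq\int\big(\tfrac12\sP(E-\gamma_0Y(x))\big)^{1/\theta}m(dx)
 \geq\Big(\frac12\int_EZ_{\gamma_0}\,d\sP\Big)^{1/\theta}.
\end{align*}
Taking $E=\{Z_{\gamma_0}>z\}$ yields $\sP(E)\lesssim z^{-1/(1-\theta)}$. Thus
$Z_{\gamma_0}\in L^p$ for some $p>1$.

By (T1), for small $\sigma>0$ the quantity
$\int e^{2\sigma^2K_N}dm=\E[Z_{\sqrt2\sigma,N}^2]$ is bounded, where $K_N$ is
viewed as a function of $x-y$. Suppose that $K\in H^\varepsilon$ with
$\varepsilon\leq1$, so that $\|K_N(\cdot+h)-K_N\|_2\lesssim|h|^\varepsilon$. The
inequality $|e^y-e^z|\leq|y-z|(e^y+e^z)$ and Cauchy--Schwarz give
$$
 \|e^{\sigma^2K_N(\cdot+h)}-e^{\sigma^2K_N}\|_1\lesssim|h|^\varepsilon.
$$
Taking $h=\pi n/|n|^2$ proves condition (i) of Theorem \ref{thm:poly}.\qed

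\section{Log-correlated fields with bounded remainder}\label{sec:exact}

Throughout this section we work under the assumptions of Theorem
\ref{thm:exact}. We write $s_*$ for the right side of \eqref{eq:formula},
$B(n,R)$ for closed balls in $\Z^d$, and $a(B)=\sum_{\xi\in B}a(\xi)$.

\subsection{Spectral cutoffs and local masses}
Fix a smooth radially nonincreasing function $\chi:\R^d\to[0,1]$, equal to one
for $|\xi|\leq1/2$ and to zero for $|\xi|\geq1$. Realize $W_j=B_j(1)$ with
independent Brownian motions $B_j$, and let $n_j$ be the frequency of $f_j$.
For $R\geq1$ put
$$
 X^R=\sum_jB_j(\chi(n_j/R))f_j,\qquad
 K^R(x)=\sum_n\chi(n/R)a(n)e^{in\cdot x}.
$$
The field $X^R$ is stationary with covariance $K^R$, and it has independent
increments in $R$. Let $(\cF_R)$ be its filtration. By Poisson summation, $K^R$
is the convolution of $K$ with a kernel of integral one and size
$O(R^d(1+R|x|)^{-d-2})$. Hence
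\begin{equation}\label{eq:cov}
 K^R(x)=\log\frac1{|x|\vee R^{-1}}+O(1).
\end{equation}

At $x=0$, this shows that $a$ has bounded mass on dyadic annuli. So the terms
with $|n-\xi|>|n|/8$ contribute $O(|n|^{-D}\log|n|)$ to the sum in
\eqref{eq:formula}. Decomposing the other terms dyadically in $|n-\xi|$, we see
that \eqref{eq:balls} with $s\leq D$ implies $s\leq s_*$. Conversely, the sum
is $\gtrsim|n|^{-D}$ and is at least $(1+R)^{-D}a(B(n,R))$. So $s_*\leq D$,
and \eqref{eq:balls} holds for $s<s_*$. It also holds for $s=0$. The two
descriptions in Theorem \ref{thm:exact} are therefore equivalent.

Let $\rho_R=\exp(\gamma X^R-\gamma^2K^R(0)/2)$. By (T5), $\int\rho_R\,dm$ is
bounded in $L^q$ for some $q>1$. Each $M_{\gamma,N}$ is a conditional expectation
of some $\rho_Rm$, and conversely. Thus $\gamma$ is regular, and
$\rho_Rm=\E[M_\gamma\mid\cF_R]$ converges to $M_\gamma$ almost surely. Moreover
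$M_\gamma=\rho_RM^{>R}$, where $M^{>R}$ is independent of $\cF_R$ and has mean
$m$. From now on, $N$ denotes a large frequency scale.

If $\Xi$ is a centered stationary Gaussian trigonometric polynomial of degree at
most $R\geq2$ and variance at most $v$, then for each $\varepsilon>0$,
\begin{equation}\label{eq:sup}
 \PP\big(\|\Xi\|_\infty>(1+\varepsilon)\sqrt{2dv\log R}\big)\lesssim R^{-\varepsilon}.
\end{equation}
Indeed, by Bernstein's inequality the maximum of $|\Xi|$ on a grid of
$O_\varepsilon(R^d)$ points is at least
$\frac{1+\varepsilon/2}{1+\varepsilon}\|\Xi\|_\infty$, and a union bound applies.

For an integer $R\geq1$, let $\mathcal Q_R$ be the partition of $\T^d$ into
$R^d$ equal cubes. The next lemma is a form of the correlation dimension
formula. We include a proof because $g$ is only measurable and all scales are
needed.

\begin{lem}\label{lem:masses}
For every $\varepsilon>0$ there is $c>0$ such that
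\begin{enumerate}[label=\textup{(\roman*)}]
\item $\PP\big(\|\rho_R\|_{L^2(m)}^2>R^{d-D+\varepsilon}\big)\lesssim R^{-c}$ for all $R\geq2$;
\item $\PP\big(\sum_{Q\in\mathcal Q_R}M_\gamma(Q)^2\geq cR^{-D-\varepsilon}\big)\geq c$
for all integers $R\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\E\int\rho_R^q\,dm\lesssim R^{\gamma^2(q^2-q)/2}$. If
$\gamma^2\leq d/2$, take $q=2$ and use Markov's inequality. Otherwise take
$q=\sqrt{2d}/\gamma<2$ and write
$\int\rho_R^2\,dm\leq\|\rho_R\|_\infty^{2-q}\int\rho_R^q\,dm$. The claim follows
from \eqref{eq:sup}, Markov's inequality and the identity
$$
 (2-q)(\gamma\sqrt{2d}-\gamma^2/2)+\gamma^2(q^2-q)/2=d-D.
$$

(ii) By H\"older's inequality, a nonnegative variable with mean one and bounded
$L^q$ norm, $q>1$, exceeds $1/2$ with probability bounded below. Applied to
$M_\gamma(\T^d)$, this settles bounded $R$.

Let $R$ be large, and fix $0<\alpha<\min\{2\gamma,\sqrt{2d}\}$ and $\eta>0$.
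Consider the set $T=\{x:|X^R(x)-\alpha\log R|\leq\eta\log R\}$ and the density
$\rho_R^{(\alpha)}$ with parameter $\alpha$. The Cameron--Martin formula gives
$\E\int_{T^c}\rho_R^{(\alpha)}dm\to0$. So
$\int_T\rho_R^{(\alpha)}dm\geq1/4$ with probability bounded below. In that case
$T$ meets $\gtrsim R^{d-\alpha^2/2-\alpha\eta}$ cubes of $\mathcal Q_R$.

The first derivatives of $X^R$ have variance $O(R^2)$. By \eqref{eq:sup}, with
probability tending to one, $X^R$ oscillates by at most $\eta\log R$ on every
cube. Then $\rho_R\gtrsim R^{\gamma\alpha-\gamma^2/2-2\gamma\eta}$ on each cube
meeting $T$.

For $R'>R$, \eqref{eq:cov} gives $K^{R'}(x)-K^R(x)\leq\log_+(1/(R|x|))+O(1)$.
After rescaling, (T5) bounds $R^dM^{>R}(Q)$ in $L^q$ for some $q>1$. Hence
$\PP(M^{>R}(Q)\geq R^{-d}/2)\geq c_0>0$. Conditionally on $\cF_R$, the proportion
of cubes with this property among those meeting $T$ has mean at least $c_0$. It
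is thus at least $c_0/2$ with conditional probability at least $c_0/2$.
Altogether, with probability bounded below,
$$
 \sum_QM_\gamma(Q)^2\gtrsim R^{-d+2\gamma\alpha-\gamma^2-\alpha^2/2-6\gamma\eta}.
$$
The exponent tends to $-D$ as $\alpha\to\min\{2\gamma,\sqrt{2d}\}$ and $\eta\to0$.
\end{proof}

\subsection{The lower bound}
We may assume that $s_*>0$. Fix $0<s<s_*$ and $0<\varepsilon<s/2$.

\begin{prop}\label{prop:increment}
Let $L$ be a sufficiently large integer, $\delta=1/L$, and
$\Delta_N=\rho_{N^{1+\delta}}-\rho_N$. There is $c>0$ such that
$$
 \PP\Big(\max_{|n|\leq N^4}|\wh\Delta_N(n)|>LN^{\varepsilon-s/2}\Big)\lesssim N^{-c}.
$$
\end{prop}

\begin{proof}
Choose $p\geq2$ with $\varepsilon p/2\geq4d+1$, and put
$\lambda=(p-1)\gamma^2$. We require $L\geq2$ and
$(3\lambda+3d+2)\delta\leq\varepsilon$. Finally, put
$$
 \eta=\frac{\delta^2}{\log(1/\delta)},\qquad J=\lceil\eta\log N\rceil.
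$$

\smallskip
\noindent\emph{Decomposition by scale and degree.}
Let $R_i=N^{i\delta}$. The blocks $X_i=X^{R_{i+1}}-X^{R_i}$, $1\leq i\leq L$,
are independent. Their covariances $\Gamma_i$ have spectrum in $B(0,R_{i+1})$,
and by \eqref{eq:cov},
\begin{equation}\label{eq:block}
 \Gamma_i(0)=\delta\log N+O(1),\qquad\Gamma_i(x)=O(1)\quad\text{for }|x|\geq1/R_i.
\end{equation}
Expand in Wick powers:
$$
 E_i=\frac{\rho_{R_{i+1}}}{\rho_{R_i}}=\sum_{l\geq0}\frac{\gamma^l}{l!}:\!X_i^l\!:.
$$
For $1<i<L$, let $E_i^-$ be the sum over $l<J$ and $E_i^+$ the sum over
$l\geq J$. Put $E_1^+=E_1$. Starting from $\Delta_N=\rho_{R_L}(E_L-1)$ and
splitting $E_{L-1},E_{L-2},\dots,E_2$ in turn, we obtain
\begin{equation}\label{eq:decomp}
 \Delta_N=\sum_{i=1}^{L-1}\rho_{R_i}H_i,\qquad
 H_i=E_i^+\Big(\prod_{i<j<L}E_j^-\Big)(E_L-1).
\end{equation}
Here $H_i$ is independent of $\cF_{R_i}$.

Let $\varphi_i^\pm$ be the sum of $(\lambda\Gamma_i)^l/l!$ over the same range
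of $l$ as in $E_i^\pm$, and set
$$
 \Phi_i=\varphi_i^+\Big(\prod_{i<j<L}\varphi_j^-\Big)(e^{\lambda\Gamma_L}-1).
$$
All these functions are even and have nonnegative Fourier coefficients. Wick
powers of different degrees are orthogonal, and
$\E[:\!X_i(x)^l\!:\,:\!X_i(y)^l\!:]=l!\,\Gamma_i(x-y)^l$. So, for deterministic
$f\in L^2(m)$, (T1) gives
\begin{equation}\label{eq:hyper}
 \Big\|\int fH_i\,dm\Big\|_{L^p(\PP)}^2
 \leq\iint f(x)\overline{f(y)}\Phi_i(x-y)\,m(dx)m(dy)
 \leq\|\wh\Phi_i\|_\infty\|f\|_{L^2(m)}^2.
\end{equation}
We claim that
\begin{equation}\label{eq:multiplier}
 \|\wh\Phi_i\|_\infty\lesssim N^{(3\lambda+3d+1)\delta}R_i^{D-d}N^{-s}.
\end{equation}

\smallskip
\noindent\emph{The low degrees.}
Write $\Phi_i=\varphi_i^+\Gamma_L\Theta$, where
$$
 \Theta=\Big(\prod_{i<j<L}\varphi_j^-\Big)\sum_{l\geq1}\frac{\lambda^l\Gamma_L^{l-1}}{l!}.
$$
Since $\varphi_j^-(0)\leq\delta^{-J}e^{\delta\lambda\Gamma_j(0)}$ and
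$\delta^{-JL}\lesssim N^\delta$, \eqref{eq:block} gives
\begin{equation}\label{eq:theta}
 \|\wh\Theta\|_{\ell^1}=\Theta(0)\lesssim N^{(2\lambda+1)\delta}.
\end{equation}

\smallskip
\noindent\emph{The high degrees.}
Let $i>1$. For $|x|\geq1/R_i$, \eqref{eq:block} gives
$|\varphi_i^+(x)|\lesssim C^J/J!$, which is $O(N^{-A})$ for every $A$. For all
$x$, we have $|\varphi_i^+(x)|\leq e^{\lambda\Gamma_i(0)}\lesssim N^{\lambda\delta}$.
Therefore
\begin{equation}\label{eq:flat}
 \|\wh{\varphi_i^+}\|_\infty\leq\|\varphi_i^+\|_{L^1(m)}
 \lesssim N^{(\lambda+d)\delta}R_i^{-d}.
\end{equation}
The same bound is trivial for $i=1$, since $R_1=N^\delta$. The terms of
$\varphi_i^+$ with $l\leq N^\delta$ have spectrum in $B(0,N^{2\delta}R_i)$. The
Fourier coefficients of the other terms have total mass at most
$\sum_{l>N^\delta}(\lambda\Gamma_i(0))^l/l!=O(N^{-A})$.

\smallskip
\noindent\emph{The top block.}
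We have $0\leq\wh\Gamma_L\leq a$, and $\wh\Gamma_L$ vanishes on $B(0,N/2)$. A
ball of radius $R\geq1$ meeting its support is contained in some $B(n',2R)$ with
$|n'|>N/2$. Since $s<s_*$, the sum in \eqref{eq:formula} at $n'$ is
$O(N^{-s})$. Hence
$$
 \sup_n\sum_{\xi\in B(n,R)}\wh\Gamma_L(\xi)\lesssim R^DN^{-s}.
$$
With \eqref{eq:flat} and the spectral localization above, this gives
$$
 \|\wh{\varphi_i^+}*\wh\Gamma_L\|_\infty
 \lesssim N^{(\lambda+d)\delta}R_i^{-d}(N^{2\delta}R_i)^DN^{-s}+N^{-A}.
$$
Take $A=2d$ and convolve with $\wh\Theta$. By \eqref{eq:theta}, this proves
\eqref{eq:multiplier}.

\smallskip
\noindent\emph{Conclusion.}
By Lemma \ref{lem:masses}(i), the $\cF_{R_i}$-measurable event
$\|\rho_{R_i}\|_{L^2(m)}^2\leq R_i^{d-D+\delta}$ fails with probability
$O(N^{-c})$. On this event, apply \eqref{eq:hyper} conditionally with
$f(x)=e^{-in\cdot x}\rho_{R_i}(x)$. The powers $R_i^{d-D}$ cancel, and we get
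$$
 \E\big[|\wh{\rho_{R_i}H_i}(n)|^p\bigm|\cF_{R_i}\big]\lesssim N^{(\varepsilon-s)p/2}.
$$
So this coefficient exceeds $N^{\varepsilon-s/2}$ with conditional probability
$O(N^{-4d-1})$. A union bound over $i$ and $|n|\leq N^4$ in \eqref{eq:decomp}
completes the proof.
\end{proof}

Put $N_j=\exp((1+\delta)^j)$. Since $(K^N)^l$ has spectrum in $B(0,lN)$,
$$
 \E\sum_{|n|\geq N^{1+\delta}}|\wh\rho_N(n)|^2
 \leq\sum_{l\geq N^\delta}\frac{(\gamma^2K^N(0))^l}{l!}=O(N^{-A})
$$
for every $A$. Together with Proposition \ref{prop:increment} and the
Borel--Cantelli lemma, this shows that almost surely, for all large $j$,
$$
 \sup_{|n|\geq N_{j+1}}|\wh\rho_{N_j}(n)|\leq N_j^{-d},\qquad
 \max_{|n|\leq N_j^4}|\wh\Delta_{N_j}(n)|\leq LN_j^{\varepsilon-s/2}.
$$
If $N_{j+1}\leq|n|<N_{j+2}$, then $|n|\leq N_l^4$ for all $l\geq j$. Hence
$$
 |\wh M_\gamma(n)|
 \leq|\wh\rho_{N_j}(n)|+\sum_{l\geq j}|\wh\Delta_{N_l}(n)|
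 \lesssim N_j^{\varepsilon-s/2}
 \leq|n|^{(\varepsilon-s/2)/(1+\delta)^2}.
$$
Letting $\delta\to0$, $\varepsilon\to0$ and $s\to s_*$ along sequences proves
$\dim_F(M_\gamma)\geq s_*$ almost surely.

\subsection{The upper bound}
Removing finitely many Fourier modes of $X$ multiplies $M_\gamma$ by a smooth
positive function. Both this function and its inverse have rapidly decaying
Fourier coefficients, so the Fourier dimension is unchanged. By Kolmogorov's
zero--one law, $\dim_F(M_\gamma)$ is almost surely constant. It is therefore
enough to bound it with positive probability.

For every finite positive measure $\nu$ and integer $R\geq1$,
\begin{equation}\label{eq:fejer}
 \sum_{|\xi|\leq R}|\wh\nu(\xi)|^2\gtrsim R^d\sum_{Q\in\mathcal Q_R}\nu(Q)^2.
\end{equation}
Indeed, the product Fej\'er kernel of degree $\lfloor R/\sqrt d\rfloor$ is
nonnegative, has coefficients in $[0,1]$, and is $\gtrsim R^d$ on a ball of
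radius $c/R$. Integrate it against $\nu\otimes\nu$, after dividing each cube into
a bounded number of pieces of diameter at most $c/R$.

By \eqref{eq:fejer}, Lemma \ref{lem:masses}(ii) and the reverse Fatou lemma,
with positive probability
$\sum_{|\xi|\leq R}|\wh M_\gamma(\xi)|^2\gtrsim R^{d-D-\varepsilon}$ for
infinitely many $R$. As $D<d$, this gives $\dim_F(M_\gamma)\leq D$.

It remains to treat the case $s_*<D$. Fix $s_*<s<D$ and $0<\varepsilon<1/2$.
Since \eqref{eq:balls} fails, there are $n_0$ with $N=|n_0|$ arbitrarily large
and integers $1\leq R\leq N/4$ such that
\begin{equation}\label{eq:heavy}
 a(B(n_0,R))\geq R^DN^{-s}.
\end{equation}
Write $X=X'+\Xi$ as a sum of independent stationary fields, where $\Xi$ has
spectral measure $N^{-\varepsilon}a\1_{B(0,2N)}$. Its variance $v$ is
$O(N^{-\varepsilon}\log N)$. If $M'$ is the chaos of $X'$, then
$$
 M_\gamma=e^{\gamma\Xi-\gamma^2v/2}M'.
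$$
By \eqref{eq:sup}, the density on the right is at most $2$ with probability
tending to one. Lemma \ref{lem:masses}(ii) then shows that, for some $c>0$, the event
$$
 \mathcal H=\Big\{\sum_{Q\in\mathcal Q_R}M'(Q)^2\geq cR^{-D-\varepsilon},\ M'(\T^d)\leq N\Big\}
$$
has probability bounded below. On $\mathcal H$, \eqref{eq:fejer} and
\eqref{eq:heavy} give
$$
 \sum_{n\in B(n_0,2R)}\ \sum_{\xi\in B(n_0,R)}a(\xi)|\wh{M'}(n-\xi)|^2
 \gtrsim R^dN^{-s-\varepsilon}.
$$
We can therefore choose $n\in B(n_0,2R)$, as a function of $M'$, for which the
inner sum is $\gtrsim N^{-s-\varepsilon}$. Note that $N/2\leq|n|\leq2N$.

Condition on $M'$, on the event $\mathcal H$, and expand
$F=\wh M_\gamma(n)=\sum_jF_j$ in the Wiener chaos of $\Xi$. Then
$$
 \|F\|_2^2\geq\|F_1\|_2^2
 =\gamma^2N^{-\varepsilon}\sum_{|\xi|\leq2N}a(\xi)|\wh{M'}(n-\xi)|^2
 \gtrsim N^{-s-2\varepsilon},
$$
while $\|F_j\|_2^2\leq N^2(\gamma^2v)^j/j!$ for all $j$. Fix an integer $J_0$
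with $\varepsilon J_0>d+4$. By (T1),
$$
 \|F\|_4^2\leq3^{J_0}\|F\|_2^2+O(N^2v^{J_0})\lesssim\|F\|_2^2.
$$
By the Paley--Zygmund inequality, $|F|^2\geq\|F\|_2^2/2$ with conditional
probability bounded below. We have thus found $c'>0$ such that
$$
 \PP\Big(\max_{N/2\leq|n|\leq2N}|\wh M_\gamma(n)|^2\geq c'N^{-s-2\varepsilon}\Big)\geq c'
$$
along a sequence $N\to\infty$. The reverse Fatou lemma gives
$\dim_F(M_\gamma)\leq s+2\varepsilon$ with positive probability, hence almost
surely. Letting $s\to s_*$ and $\varepsilon\to0$ completes the proof of Theorem
\ref{thm:exact}.\qed

\subsection{Proof of Corollary \ref{cor:rough}}
Throughout, $1\leq R\leq|n|/4$.

(i) The sum in \eqref{eq:formula} is at least $a(n)$, which gives the upper
bound. Since $\sum_na(n)=\infty$, we have $\beta\leq d$. For $0<\beta'<\beta$,
$$
 a(B(n,R))\lesssim\min\{1,R^d|n|^{-\beta'}\}\leq R^D|n|^{-\beta'D/d},
$$
and \eqref{eq:balls} gives the lower bound.

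(ii) Put $h=K-K_*$. Since $a\geq0$,
$$
 a(B(n,R))\leq\sum_\xi\chi\Big(\frac{\xi-n}{2R}\Big)\wh h(\xi)+O\big((R/|n|)^d\big).
$$
The sum pairs $h$ with a kernel of bounded $L^1$ norm which annihilates
trigonometric polynomials of degree less than $|n|/2$. By Jackson's
approximation theorem it is $O(|n|^{-\alpha})$. So \eqref{eq:balls} holds with
$s=\min\{\alpha,D\}$. Equality is attained by the example below with $u=\alpha$
and $v=0$. There $K-K_*$ is a lacunary series, which lies in $C^\alpha$ for
noninteger $\alpha$.

(iii) Let $\Lambda_j=B(2^je_1,2^{vj})$, where $e_1$ is the first basis vector,
and set
$$
 K(x)=K_*(x)+\sum_{j\geq1}\frac{j^{-2}2^{-uj}}{|\Lambda_j|}
 \sum_{\xi\in\Lambda_j}\cos(\xi\cdot x).
$$
The series converges uniformly and has nonnegative coefficients. For large
$|n|$, the ball $B(n,R)$ meets only a bounded number of the sets $\pm\Lambda_j$,
all with $2^j$ comparable to $|n|$. They contribute at most a constant times
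$$
 |n|^{-u}\min\{1,(R/|n|^v)^d\}\leq R^D|n|^{-u-vD}
$$
to $a(B(n,R))$. This bound is attained up to a logarithmic factor at $n=2^je_1$
and $R=\lceil2^{vj}\rceil$. The criterion \eqref{eq:balls} gives
$\dim_F(M_\gamma)=\min\{D,u+vD\}$.\qed

\end{document}
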